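\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\def\e{\varepsilon}
\def\Z{\mathbf{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title[Exclusion process with site disorder]
{Cube-root fluctuation bounds in an asymmetric exclusion process
with site disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the totally asymmetric simple exclusion process with frozen
jump rates attached to the sites. Its equilibria are not known
explicitly. Tripathy and Barma predicted that, outside the plateau of the
flux, the current across a characteristic fluctuates on the scale
$t^{1/3}$, as it does without disorder. We prove the upper bound in this
prediction. For i.i.d.\ rates and almost every density outside the
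plateau, the quenched variance has mean $O(t^{2/3})$. For an arbitrary
sequence of rates bounded away from zero and infinity, the variance is
$O(t^{2/3})$ for most values of the current. For the process fed by a
Poisson stream we show that the exponent cannot be lowered in any
environment. The proofs use no exact formula. They rest on an inequality
that compares a passage time with its translates in time.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the totally asymmetric simple exclusion process on $\Z$
with site-dependent rates. The variable $\eta_x(t)\in\{0,1\}$ is the
number of particles at site $x$ at time $t$. Bond $x$ joins the sites $x$
and $x+1$ and carries a Poisson clock of rate $p_x$. When this clock rings,
a particle at $x$ moves to $x+1$ if that site is empty. The rates
$\mathbf{p}=\{p_x\}$ do not change in time, and
\[
0<c\le p_x\le 1\qquad\text{for all $x$.}
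\]
In the main example they are i.i.d., and $c$ is the smallest point in the
support of their law.

We follow the process through its height function. The integer $h_x(t)$
increases by one at each jump across bond $x$, and
$h_{x-1}(t)-h_x(t)=\eta_x(t)$. Thus $h_y(t)-h_x(0)$ is the net number of
particles that pass an observer who leaves bond $x$ at time $0$ and
reaches bond $y$ at time $t$.

One can also think of a line of servers with rates $p_x$, each with room
for one customer. With unlimited room, this line of queues is the gap
process of an exclusion process whose rates are attached to the particles.
For that model Grigorescu, Kang and Sepp\"al\"ainen \cite{GKS} found the
order of the first correction to the hydrodynamic limit at low particle
density. They compared the process with its product equilibria and used
Burke's theorem. Neither tool is available when the room is finite, and we
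ask about the correction in that case.

The leading order is understood. For i.i.d.\ rates Sepp\"al\"ainen
\cite{Sep} proved a hydrodynamic limit with a concave flux, symmetric about
density $1/2$. The maximum of the flux is $c/4$
\cite[Proposition 2.1]{BB}. Tripathy and Barma \cite{TB2} predicted that it
is attained on a whole interval of densities, the plateau. This was proved
by Bahadoran and Bodineau \cite{BB} for dilute disorder under a tail
condition, and by Sly \cite{Sly} in general. Krug \cite{Krug} reviews the
phase separation associated with the plateau.

Outside the plateau, disturbances travel with a nonzero characteristic
speed. Tripathy and Barma \cite{TB1,TB2} argued that the disorder then
leaves the process in the Kardar--Parisi--Zhang (KPZ) class; see also
\cite{Barma}. For fixed rates, an observer who moves with the
characteristic should see fluctuations of order $t^{1/3}$. For constant
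rates this is a theorem \cite{Joh,FS,BCS}. The same exponent was found for
the partially asymmetric process \cite{BS} and for an exactly solvable
growth model with random rates \cite{GTW}. These proofs need determinantal
formulas or explicit equilibria. For site disorder the only bound we know
of is the $t^{1/2}$ that comes from general concentration inequalities.

We bring this bound down to $t^{1/3}$, at almost every density outside the
plateau. Site disorder destroys translation invariance in space but
preserves it in time, and this one symmetry turns out to be enough. We
shift a passage time by an amount $u$ in time, keep the clocks fixed, and
differentiate in $u$. After an integration by parts, the optimal paths of
the two passage times contribute only at the two ends of their common part.
Two bounds follow. The equilibrium current through a fixed bond is at most
diffusive, and the variance of a passage time is at most a constant times
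the transversal spread of its optimal paths. Convexity then closes the
estimate at the exponent $1/3$.

The idea of translating the noise and integrating by parts comes from the
proof by Gu and Quastel \cite{GQ} that Brownian motion is invariant for the
KPZ equation. The control of exit points by a change of density, and the
change of measure in our lower bound, come from Cator and Groeneboom
\cite{CG} and Bal\'azs, Cator and Sepp\"al\"ainen \cite{BCS}. Curvature was
used to control optimal paths by Newman and Piza \cite{NP}. Bates and Shen
\cite{BaS} propose negative association as a different route to exponents
in models that are not solvable. Recent preprints of Bou-Rabee, Yang and
Zhang \cite{BYZ} announce KPZ universality for planar last- and
first-passage percolation. We know these only by title and use nothing from
them, so we cannot exclude an overlap of methods.

\section{The results}

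The symbols $P$, $E$ and $\Var$ refer to the process with fixed rates. When
the rates are random, $\mathbb{E}$ is the average over them. Lebesgue
measure is denoted by $|\cdot|$.

We first specify the equilibria. Let $a\in\Z$ and $0<j<c/4$. Remove the
sites to the left of $a$ and turn site $a$ into a waiting room of unlimited
size. Particles arrive in it according to a Poisson process $N$ of rate
$j$, and leave it across bond $a$. Starting this system empty in the remote
past gives a stationary process (Section \ref{sec-var}). We call it the
\emph{process fed at $a$}. Its mean current through every bond is $j$.

An \emph{equilibrium of current $j$} is a weak limit point, as
$a\to-\infty$, of the law of the configuration of the fed process. Limit
points exist by compactness, and they are invariant for the process on
$\Z$. These are the equilibria of low density. Those of high density are
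obtained by exchanging particles with holes and reflecting the lattice, and
our results carry over to them. For i.i.d.\ rates, $0<j<c/4$ is the entire
range of positive currents off the plateau.

The first theorem concerns an observer at rest.

\begin{thm}\label{T1}
There is an absolute constant $C$ with the following property. For all
rates, all $0<j<c/4$ and all $t\ge1$,
\[
E\exp\Bigl\{\frac{|h_x(t)-h_x(0)-jt|}{2\sqrt t}\Bigr\}\le C
\]
in every equilibrium of current $j$, and in the process fed at any
$a\le x$.
\end{thm}

Now let the observer move from bond $x$ to bond $y>x$. Put $L=y-x$ and
\[
V_{x,y}(j,t)=\sup\Var[h_y(t)-h_x(0)],
\]
where the supremum is over the equilibria of current $j$. For the process
fed at $0$ put
\[
V^*_L(j,t)=\Var[h_L(t)-N(0)].
\]
The time $\tau_{x,y}(j)$ that the characteristic needs to go from $x$ to $y$
is defined in \eqref{def-tau}. It depends only on $j$ and the rates, and it
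is continuous and nondecreasing in $j$.

\begin{thm}\label{T2}
Let the rates be arbitrary in $[c,1]$, and let $0<j_*<c/4$.

{\rm (a)} There is a constant $C=C(c,j_*)$ such that
$L\le\tau_{x,y}(j)\le CL$ for $0<j\le j_*$, and such that for every
$\lambda>0$
\[
V_{x,y}\bigl(j,\tau_{x,y}(j)\bigr)\le\lambda L^{2/3}
\]
for all $j\in(0,j_*]$ outside a set of measure at most $C\lambda^{-3/2}$.
The same holds for $V^*_L(j,\tau_{0,L}(j))$.

{\rm (b)} For almost every $j\in(0,c/4)$ there are a constant
$C=C(\mathbf{p},j)$ and times $t_L\in[L,CL]$ such that
\[
V_{0,L}(j,t_L)\le CL^{2/3}(\log L)^4\qquad\text{for all $L\ge2$.}
\]
\end{thm}

Since $3/2>1$, part (a) implies that the variance averaged over
$j\in(0,j_*]$ is at most $CL^{2/3}$. For i.i.d.\ rates we get the predicted
bound at a fixed density, with no logarithm.

\begin{thm}\label{T3}
Let the rates be i.i.d. There is a nonrandom, convex and increasing
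function $\rho$ on $(0,c/4)$ such that, for almost all rates, every
equilibrium of current $j$ has density $\rho(j)$. Suppose that
\begin{equation}\label{ass}
\rho(j')=\rho(j)+\rho'(j)(j'-j)+O\bigl((j'-j)^2\bigr)
\qquad\text{as $j'\to j$,}
\end{equation}
which is true for almost every $j$. Then $\tau_{0,L}(j)/L\to\rho'(j)$
almost surely, and there is a constant $C$ such that
\[
\mathbb{E}\,V_{0,L}\bigl(j,\tau_{0,L}(j)\bigr)\le CL^{2/3}
\qquad\text{for all $L\ge1$.}
\]
\end{thm}

The proof bounds $V_{0,L}$ by a measurable function of the rates and
estimates the mean of that function. By its description, $\rho$ is the
inverse of the increasing branch of the flux, so $1/\rho'(j)$ is the
characteristic speed. It is locally bi-Lipschitz, so ``almost every
current'' and ``almost every density'' mean the same thing.

The last theorem shows that for the fed process the exponent in Theorem
\ref{T2} cannot be lowered, whatever the rates are.

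\begin{thm}\label{T4}
Let the rates be arbitrary in $[c,1]$, and let $0<j_*<c/4$.

{\rm (a)} Given $j_0\in(0,j_*)$ and $A<\infty$, there is a constant
$C=C(j_0,A)$ such that for every $\delta>0$
\[
\inf_{j_0\le j\le j_*}V^*_L(j,t)\ge\delta L^{2/3}
\]
for all $t\in[0,AL]$ outside a set of measure at most $C\delta L$.

{\rm (b)} There are $j_0\in(0,j_*)$, $\kappa>0$ and $L_0$, depending only on
$c$ and $j_*$, such that for $L\ge L_0$
\[
\tau_{0,L}(j_*)-\tau_{0,L}(j_0)\ge\kappa L
\quad\text{and}\quad
\sup_{j_0\le j\le j_*}V_L^*\bigl(j,\tau_{0,L}(j)\bigr)\ge\kappa L^{2/3}.
\]
\end{thm}

These theorems fall short of the full prediction in two ways. First, the
upper bound holds for most currents and the lower bound for most
characteristic directions. To have both at a prescribed density one would
need two-sided bounds on the curvature of the flux, which we do not have.
Second, the lower bound uses the randomness of the Poisson stream, and we
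do not prove it for the equilibria on $\Z$. We also obtain no limit
distribution.

\section{Variational representations}\label{sec-var}

We use a path form of the variational coupling of \cite{Sep}. A ring of the
clock of bond $x$ at time $s$ is written $(x,s)$. Its effect on the height
function is
\[
h_x\longmapsto\min\{h_x+1,\;h_{x-1},\;h_{x+1}+1\}.
\]
A \emph{path} is a step function $\gamma$ from a time interval into the
set of bonds. It has finitely many jumps, each to a neighboring bond, and
none at the time of a ring of a bond it can visit. Its \emph{cost} is the
number of its jumps to the left plus the number of rings $(x,s)$ with
$\gamma(s)=x$. Let $D(x,s;y,t)$ be the least cost of a path from bond $x$
at time $s$ to bond $y$ at time $t$. Induction over the rings gives
\begin{equation}\label{var1}
h_y(t)=\min_x\{h_x(s)+D(x,s;y,t)\}.
\end{equation}
Such formulas are meant for $s$ and $t$ that are not ring times, and are
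extended by right continuity.

For $x\le y$, let $d(s,t)=d_{x,y}(s,t)$ be the least cost from $(x,s)$ to
$(y,t)$ among paths that stay on the bonds $\ge x$, and put $d(t,t)=0$.
Jumps to the right are free, so $d(s,t)$ is nonincreasing in $s$. With
$L=y-x$ define
\[
Y_j=\sup_{s\ge0}\{js-d(-s,0)\}.
\]
This is the backlog that an input of constant rate $j$ at bond $x$ would
create between $x$ and $y$. It is convex in $j$ and vanishes for $j\le0$.

\begin{lm}\label{tail-lm}
For $0<j<c/4$ there are $C,\kappa>0$, depending only on $c$ and $j$, such
that $P(Y_j>L+v)\le Ce^{-\kappa v}$ for $v\ge1$.
\end{lm}

\begin{proof}
Thin all clocks to rate $c$. With the thinned clocks run a process on $\Z$
from time $-n$, starting with a particle at site $x$ and i.i.d.\ geometric
gaps of mean one. Let $\tilde h$ be its height function. Thinning lowers
costs, so \eqref{var1} gives
\[
d(-n,0)\ge\tilde h_y(0)-\tilde h_x(-n)\ge\tilde h_x(0)-\tilde h_x(-n)-L.
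\]
By Burke's theorem each particle of this process moves as a Poisson process
of rate $c/2$. The initial distance from $x$ to the $k$th particle on its
left is a sum of $k$ i.i.d.\ geometric variables of mean $2$. Take
$k=\lceil jn\rceil$. Since $2j<c/2$, standard large deviation bounds give
$P\{d(-n,0)<jn-L\}\le Ce^{-\kappa n}$. If $Y_j>L+v$, this event occurs for
some integer $n\ge v-1$.
\end{proof}

By applying the lemma with a larger current, we see that
$js-d(-s,0)\to-\infty$ linearly in $s$. For $j<c/4$ set
\begin{equation}\label{def-tau}
\Theta(j)=\Theta_{x,y}(j)=EY_j,\qquad\tau(j)=\tau_{x,y}(j)=\Theta'(j),
\end{equation}
where we take the right derivative at $j=0$. Put $M=\sum_{z=x}^y1/p_z$, so
that $M\ge L$.

\begin{lm}\label{tau-lm}
The function $\Theta$ is continuously differentiable on $(0,c/4)$. For
$L\ge1$ and $0<j\le j_1<c/4$,
\[
\Theta(j)\ge jM+Lje^{-1/j}
\qquad\text{and}\qquad
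M+Le^{-1/j}\le\tau(j)\le C(c,j_1)L.
\]
\end{lm}

\begin{proof}
The supremum defining $Y_j$ is approached at ring times. A tie would force
two ring times to differ by a multiple of $1/j$, which has probability
zero. So at each fixed $j>0$ the convex function $Y_j$ is almost surely
differentiable, and the first claim follows. The upper bound on $\tau$
follows from convexity and Lemma \ref{tail-lm}.

For the lower bound build a path backward in time from $(y,0)$, through the
bonds $z=y,y-1,\dots,x$. Stay on $z$ up to the first ring encountered. If
the time from that ring to the next exceeds $1/j$, pay for the first ring
and stay up to the next. Then move on. The time of arrival on $z$ is
independent of the clock of $z$. Hence bond $z$ contributes
\[
\frac j{p_z}+\frac j{p_z}e^{-p_z/j}\ge\frac j{p_z}+je^{-1/j}
\]
to the mean of $js$ minus the cost. Finally $\tau(j)\ge\Theta(j)/j$ by
convexity.
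\end{proof}

To describe the process fed at $a$, regard $N$ as the clock of an extra bond
$a-1$, the \emph{inlet}, and forbid jumps onto this bond. If the system is
empty at time $-T$, its heights are
\begin{equation}\label{var2}
h^T_y(t)=N(-T)+D(a-1,-T;y,t)=\min_{-T\le s\le t}\{N(s)+d_{a,y}(s,t)\}.
\end{equation}
By Lemma \ref{tail-lm} the right-hand side does not depend on $T$ once $T$
is large. The limit $h_y(t)$ is the fed process. The difference
$N(t)-h_y(t)$ is stationary and has all moments, so the mean current is
$j$. Splitting a path at its last visit to bond $x$ gives
\begin{equation}\label{var3}
h_y(t)=\inf_{s\le t}\{H(s)+d_{x,y}(s,t)\}
\end{equation}
for $a\le x<y$, with $H=h_x$. If $x=a$, this also holds with $H=N$.

Suppose that the fed configurations converge in law to an equilibrium along
a sequence $a\to-\infty$. Then the variables $h_y(t)-h_x(0)$ also converge
in law, because influence spreads at finite speed. By Fatou's lemma it is
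therefore enough to prove upper bounds for the fed processes, uniformly
in $a$.

\section{Proof of Theorem \ref{T1}}

All our upper bounds come from the following lemma. Restrict paths to a
finite interval of bonds, with or without an inlet at its left end. Call
\[
f=\min\Bigl\{w_0,\ \min_{1\le k\le m}\bigl[w_k+D(x_k,s_k;y,t)\bigr]\Bigr\}
\]
a \emph{passage variable} if $s_1<\dots<s_m<t$, $x_k\le y$, the $w_k$ are
integers, and $w_0\in\Z\cup\{\infty\}$. The \emph{terminal times} of $f$
are $s_1,\dots,s_m,t$. A path that achieves the minimum is \emph{optimal}.
Let $f_u$ be the passage variable obtained by adding $u$ to all terminal
times, with the clocks unchanged. Let $\mathcal M_u$ be the event that some
optimal path of $f_u$ and some optimal path of $f_0$ occupy the same bond at
the same time. Write $\Delta\phi(z)=\phi(z+1)-2\phi(z)+\phi(z-1)$.

\begin{lm}\label{key-lm}
Let $\phi:\Z\to\mathbf{R}$ grow at most exponentially. Then
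$E\phi(f_u-f_0)$ is continuous in $u$, and for all but finitely many $u$
\begin{equation}\label{key}
\Bigl|\frac d{du}E\phi(f_u-f_0)\Bigr|
\le4E\bigl[\,|\Delta\phi(f_u-f_0)|\,;\,\mathcal M_u\bigr].
\end{equation}
\end{lm}

\begin{proof}
A passage variable depends only on the order in time of the rings and the
terminal times. Its absolute value is at most a constant plus the number of
rings in a bounded time interval. This gives continuity, and the
integrability needed below. Fix $u$ such that $f_u$ and $f_0$ have no
common terminal time. From now on write $f=f_u$ and $g=f_0$.

\smallskip
\emph{Step 1. Integration by parts.}
Given a time $s$, let $f^x$ and $g^x$ be the values after an extra ring
$(x,s)$ is added. Let $f^{xy}$ be the value after a ring at $x$ and,
immediately afterwards, a ring at $y$ are added. If $s$ is a terminal time
of $f$, write $f^{x-}$ or $f^{x+}$ according as the extra ring comes just
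before or just after $s$.

When a marked time moves forward by $\delta$, it passes exactly one ring,
at bond $y$, with probability $p_y\delta+O(\delta^2)$. It passes more than
one with probability $O(\delta^2)$. Moving the terminal times of $f$ thus
gives
\begin{equation}\label{ibp1}
\frac d{du}E\phi(f-g)=\sum_{s}\sum_yp_y
E\bigl[\phi(f^{y-}-g^y)-\phi(f^{y+}-g^y)\bigr],
\end{equation}
where $s$ runs over these times. Next consider
\[
I(s)=\sum_xp_xE\bigl[\phi(f^x-g)-\phi(f-g)\bigr],
\]
in which only $f$ sees the extra ring. This function vanishes for large
$|s|$. Moving the extra ring gives, away from all terminal times,
\begin{equation}\label{ibp2}
I'(s)=\sum_{x,y}p_xp_yE\bigl[\phi(f^{yx}-g^y)-\phi(f^{xy}-g^y)\bigr].
\end{equation}
The function $I$ is continuous except at the terminal times of $f$, where
it jumps by $\sum_yp_yE[\phi(f^{y+}-g)-\phi(f^{y-}-g)]$. The integral of
$I'$ and the jumps of $I$ sum to zero. Add this zero to \eqref{ibp1}, and in
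\eqref{ibp2} combine the terms $(x,y)$ and $(y,x)$. We get
\begin{equation}\label{ibp3}
\frac d{du}E\phi(f-g)=\sum_s\sum_yp_yE\,T_y(s)
+\int\sum_{x<y}p_xp_yE\,B_{xy}(s)\,ds,
\end{equation}
where
\begin{align*}
T_y&=\phi(f^{y-}-g^y)-\phi(f^{y+}-g^y)-\phi(f^{y-}-g)+\phi(f^{y+}-g),\\
B_{xy}&=\phi(f^{yx}-g^y)-\phi(f^{xy}-g^y)-\phi(f^{yx}-g^x)+\phi(f^{xy}-g^x).
\end{align*}

\emph{Step 2. The effect of extra rings.}
Let $A_f(s)$ be the set of positions at time $s$ of the optimal paths of
$f$. Include in it a symbol $\partial$ if some optimal path is not present
at time $s$, or if $f=w_0$. Define $A_g(s)$ likewise. The jumps of a path
can be moved freely between consecutive rings, as long as their order is
kept. So $A_f$ is constant on any interval without rings or terminal times
of $f$.

Costs are integers. Hence $f^x=f+1$ if $A_f(s)=\{x\}$, and $f^x=f$
otherwise. The same holds for $g$.

Now let $x\ne y$. If $A_f(s)\not\subset\{x,y\}$, then $f^{xy}=f^{yx}=f$. If
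$A_f(s)\subset\{x,y\}$, then $f^{xy}\in\{f,f+1\}$. In this case $f^{xy}=f$
exactly when some optimal path is at $y$ during the first extra ring and at
$x$ during the second. Therefore $f^{xy}\ne f^{yx}$ implies that
$A_f(s)=\{x,y\}$, and that some optimal path of $f$ can jump between $x$
and $y$ at time $s$.

It follows that each of $T_y$ and $B_{xy}$ equals $0$ or
$\pm\Delta\phi(f-g)$. Put $\Psi=|\Delta\phi(f-g)|$.

\smallskip
\emph{Step 3. The terminal terms.}
If $T_y(s)\ne0$, then $A_g(s)=\{y\}$, and exactly one of $A_f(s-)$ and
$A_f(s+)$ equals $\{y\}$. So $\mathcal M_u$ occurs, and $s$ determines $y$.
At a starting time from which no optimal path starts, $A_f(s-)=A_f(s+)$. At
a starting time that precedes the start of some optimal path, both sets
contain $\partial$. So $s$ is either the final time of $f$ or the last time
at which an optimal path of $f$ starts. Since $p_y\le1$, the first sum in
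\eqref{ibp3} is at most $2E[\Psi;\mathcal M_u]$ in absolute value.

\smallskip
\emph{Step 4. The bulk terms.}
For an ordered pair $(x,y)$, let $\mathcal E(x,y,s)$ be the event that
$A_g(s)=\{x\}$, $A_f(s)=\{x,y\}$, and some optimal path of $f$ can jump
between $x$ and $y$ at time $s$. If $B_{xy}(s)\ne0$, then
$\mathcal E(x,y,s)$ or $\mathcal E(y,x,s)$ occurs. Let
$\mathcal E(y,s)=\bigcup_x\mathcal E(x,y,s)$, a disjoint union. The integral
in \eqref{ibp3} is at most
\begin{equation}\label{bulk}
\int\sum_yp_yE[\Psi;\mathcal E(y,s)]\,ds
\end{equation}
in absolute value.

Call a ring $(y,s)$ \emph{special} if $\mathcal E(y,s)$ occurs after this
ring is deleted. On $\mathcal E(y,s)$, adding the ring $(y,s)$ changes
neither $f$ nor $g$. By the Mecke formula \cite[Theorem 4.1]{LP},
\eqref{bulk} is therefore the expectation of $\Psi$ times the number of
special rings.

Let $(y,s)$ be special, with associated bond $x$, and let the ring be
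present. Then all optimal paths of $f$ and of $g$ pass through $(x,s)$, so
$\mathcal M_u$ occurs. Moreover $A_g=\{x\}$ just before and just after $s$.
The path of $f$ in the definition of $\mathcal E(x,y,s)$ can still avoid the
ring: it jumps from $y$ to $x$ just before $s$, or from $x$ to $y$ just
after $s$. Hence
\begin{equation}\label{side}
A_f(s-)\ne A_g(s-)\qquad\text{or}\qquad A_f(s+)\ne A_g(s+).
\end{equation}
Now take two special rings at times $s<s'$, with associated bonds $x$ and
$x'$. Between these times the optimal paths of $f$ are exactly the cheapest
paths from $(x,s)$ to $(x',s')$, and so are those of $g$. Thus $A_f=A_g$ on
$(s,s')$. If there were three special rings, the middle one would violate
\eqref{side}. So there are at most two, and \eqref{bulk} is at most
$2E[\Psi;\mathcal M_u]$. Together with Step 3 this proves \eqref{key}.
\end{proof}

We deduce Theorem \ref{T1}. For $\phi(z)=e^{\lambda z}$ with
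$|\lambda|\le1$ we have $0\le\Delta\phi\le2\lambda^2\phi$. By Gronwall's
inequality, $Ee^{\lambda(f_t-f_0)}\le e^{8\lambda^2t}$. With
$\lambda=\pm t^{-1/2}$ this gives
\[
E\exp\bigl\{|f_t-f_0|/\sqrt t\bigr\}\le2e^8\qquad\text{for $t\ge1$.}
\]
Take $f=D(a-1,-T;x,0)$, with paths restricted to the bonds $\le x+n$. By
Fatou's lemma the bound survives the limit $n\to\infty$. In that limit
\eqref{var2} gives
\[
h_x^{T-t}(t)-h^T_x(0)-jt=(f_t-f_0)+\bigl[N(t-T)-N(-T)-jt\bigr].
\]
The last term is a centered Poisson variable of variance at most $t$. Apply
the Cauchy--Schwarz inequality and let $T\to\infty$. \qed

\section{Proof of Theorem \ref{T2}}

Fix $x<y$ and $j_1=(j_*+c/4)/2$. For $0<j<j_1$ and $0<\e\le j_1-j$ put
\[
\osc(j,\e)=\tau(j+\e)-\tau(j-\e).
\]
The scale that governs the fluctuations is
\[
e(j)=e_{x,y}(j)=\sup\bigl\{\e\in(0,j_1-j]:\ \osc(j,\e)\le\e^{-2}\bigr\}.
\]
Since $\tau$ is bounded and nondecreasing on $(-\infty,j_1]$, we have
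$0<e(j)\le1$. Comparison of nested intervals gives
\begin{equation}\label{e1}
e(j')\ge e(j)/2\qquad\text{if $j'>0$ and $|j'-j|\le e(j)/2$.}
\end{equation}
If $e(j)<\e'\le\e$, then $\osc(j,\e)\ge\osc(j,\e')>(\e')^{-2}$. Hence
\begin{equation}\label{e2}
e(j)^{-2}\le\e^{-2}+\osc(j,\e)\qquad\text{for all $0<\e\le j_1-j$.}
\end{equation}
Theorem \ref{T2} will follow from this proposition.

\begin{prop}\label{main-prop}
There is an absolute constant $C$ such that the following holds. Let
$0<j<j_1$, and let $h_y$ and $H$ be as in \eqref{var3} for a process fed at
rate $j$. Then
\[
E\bigl[\,j\tau(j)+H(0)-h_y(\tau(j))-\Theta(j)\,\bigr]^2\le Ce(j)^{-2}.
\]
\end{prop}

We first treat the input of constant rate, and then compare $H$ with it.

\subsection{Input of constant rate}

For $0<j<j_1$ let $\sigma_j^2=\Var Y_j$ and
\[
R=\sup\bigl\{|s-\tau(j)|:\ s\ge0,\ js-d(-s,0)\ge Y_j-4\bigr\}.
\]
Thus $R$ measures the spread of the nearly optimal starting times.

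\begin{lm}\label{var-lm}
$\sigma_j\le4(ER)^{1/2}+2$.
\end{lm}

\begin{proof}
For $v\le t$ put $G_t(v)=j(t-v)-d(v,t)$ and $Y(t)=\sup_{v\le t}G_t(v)$. Let
$R(t)$ be the corresponding time translate of $R$. Consider the
integer-valued variables
\[
f_t=\min_{k=0,1,2,\dots}\bigl\{\lceil-jk\rceil+d(t-k,t)\bigr\}
=\min_k\lceil-G_t(t-k)\rceil .
\]
Since $d$ is monotone, $\max_kG_t(t-k)\ge Y(t)-1$. Hence
$|f_t+Y(t)|\le2$, and every optimal starting time $v$ of $f_t$ satisfies
$G_t(v)\ge Y(t)-2$.

If we keep only $k\le n$ and the bonds in $[x,y+n]$, then $f_0$ becomes a
passage variable, with $w_0=0$. For fixed $u$ and large $n$ this truncation
changes neither $f_0$ and $f_u$ nor their optimal paths. Indeed, optimal
starting times are bounded, and a visit to bond $y+m$ costs at least $m$.
Apply Lemma \ref{key-lm} with $\phi(z)=z^2$ and let $n\to\infty$. Fatou's
lemma and bounded convergence give
\begin{equation}\label{cov}
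E(f_U-f_0)^2\le8\int_0^UP(\mathcal M_u)\,du .
\end{equation}
The clocks are mixing under time shifts and $f_0\in L^2$. So the left-hand
side tends to $2\Var f_0$ as $U\to\infty$.

On $\mathcal M_u$, take two optimal paths that meet. Say the path of $f_0$
starts at time $v_0$ and that of $f_u$ at time $v$. Exchanging their
initial segments gives $d(v,0)+d(v_0,u)\le d(v_0,0)+d(v,u)$. Thus
\[
G_0(v)+G_u(v_0)\ge G_0(v_0)+G_u(v)\ge Y(0)+Y(u)-4,
\]
and so $G_0(v)\ge Y(0)-4$. The time $v$ is nearly optimal for both
endpoints:
\[
|-v-\tau(j)|\le R(0),\qquad|u-v-\tau(j)|\le R(u).
\]
Therefore $u\le R(0)+R(u)$, and $P(\mathcal M_u)\le2P(R\ge u/2)$. Now
\eqref{cov} gives $\Var f_0\le16ER$.
\end{proof}

Next we bound $R$ in terms of the fluctuations at neighboring currents. Put
$\e=e(j)/2$ and
\[
U_\pm=Y_{j\pm\e}-Y_j\mp\e\tau(j).
\]

\begin{lm}\label{close-lm}
There is an absolute constant $C$ such that for $0<j<j_1$
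\[
\sigma_j+\|U_+\|_2+\|U_-\|_2+\e\|R\|_2\le C/\e .
\]
\end{lm}

\begin{proof}
If $js-d(-s,0)\ge Y_j-4$, then $Y_{j\pm\e}\ge Y_j-4\pm\e s$. Hence
\begin{equation}\label{RU}
\e R\le|U_+|+|U_-|+4.
\end{equation}
By convexity $EU_\pm\ge0$ and $EU_++EU_-\le\e\osc(j,\e)\le1/\e$.

Let $B=\sup_{0<j<j_1}\sigma_je(j)$, which is finite by Lemma \ref{tail-lm}.
By \eqref{e1}, each of $Y_{j-\e}$, $Y_j$ and $Y_{j+\e}$ has standard
deviation at most $B/\e$. (If $j-\e\le0$, then $Y_{j-\e}=0$.) Consequently
\[
\|U_+\|_2+\|U_-\|_2\le(4B+1)/\e,\qquad\|R\|_2\le(4B+5)/\e^2 .
\]
Lemma \ref{var-lm} now gives $\sigma_j\e\le4\sqrt{4B+5}+2$ for every $j$.
Taking the supremum, $B\le8\sqrt{4B+5}+4$. So $B$ is bounded by an absolute
constant.
\end{proof}

\subsection{Proof of Proposition \ref{main-prop}}

Write $\tau=\tau(j)$ and $\e=e(j)/2$. Put
\[
X(s)=H(-\tau)-H(-s)-j(s-\tau),\qquad
\Xi=\sup_{s}\bigl\{|X(s)|-\e|s-\tau|\bigr\}.
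\]
We claim that
\begin{equation}\label{Xi}
\|\Xi\|_2\le C/\e .
\end{equation}
An increment of $X$ over a time $m\ge1$ has $L^6$ norm at most $C\sqrt m$.
This is Theorem \ref{T1} if $H=h_x$, and is elementary if $H=N$. Let
$X^*_n=\sup_{|s-\tau|\le n}|X(s)|$. Use dyadic chaining on the grid
$\tau+\Z$, and the monotonicity of $H$ between grid points. For $n=2^k$
this gives
\[
\|X^*_n\|_6\le C+C\sum_{i=0}^k2^{(k-i)/6}2^{i/2}\le C\sqrt n ,
\]
and the same bound follows for all $n\ge1$. With $n=\e^{-2}$,
\[
E\Xi^2\le E(X^*_n)^2+\sum_{k\ge0}\frac{E(X^*_{2^{k+1}n})^6}{(\e2^kn)^4}
\le C\e^{-2}.
\]
This proves \eqref{Xi}.

By stationarity we may shift time by $\tau$ and study
$Q=j\tau+H(-\tau)-h_y(0)$. By \eqref{var3},
\[
Q=\sup_{s\ge0}\{js-d(-s,0)+X(s)\}.
\]
Since $X(s)\le\Xi+\e|s-\tau|$,
\[
Q\le\Xi+\max\{Y_{j+\e}-\e\tau,\;Y_{j-\e}+\e\tau\}
=Y_j+\Xi+\max\{U_+,U_-\}.
\]
Evaluating at a nearly optimal $s$ for $Y_j$ gives
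\[
Q\ge Y_j-4-\Xi-\e R .
\]
Lemma \ref{close-lm} and \eqref{Xi} now yield $\|Q-\Theta(j)\|_2\le C/\e$.
No independence between $H$ and $d$ was needed. \qed

\subsection{Completion of the proof}

By Proposition \ref{main-prop} and the last paragraph of Section
\ref{sec-var},
\begin{equation}\label{Ve}
V_{x,y}(j,\tau_{x,y}(j))\le Ce_{x,y}(j)^{-2},\qquad
V^*_L(j,\tau_{0,L}(j))\le Ce_{0,L}(j)^{-2}.
\end{equation}
Let $\e\le j_1-j_*$. By Lemma \ref{tau-lm},
\[
\int_0^{j_*}\osc(j,\e)\,dj\le2\e\,\tau(j_1)\le C\e L .
\]
By \eqref{e2} and Markov's inequality, the set of $j\le j_*$ with
$e(j)^{-2}>2\e^{-2}$ has measure at most $C\e^3L$. After increasing $C$ to
cover small $v$, we obtain
\begin{equation}\label{weak}
\bigl|\{j\in(0,j_*]:\ 1/e_{x,y}(j)>v\}\bigr|\le CL/v^3
\qquad\text{for all $v>0$.}
\end{equation}
Part (a) follows from \eqref{Ve}, \eqref{weak} and Lemma \ref{tau-lm}.

For part (b), consider the dyadic blocks $[i2^m,(i+1)2^m]\subset[0,2^k]$,
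$0\le m\le k$. By \eqref{weak}, the set of $j\le j_*$ for which one of these
blocks has $1/e(j)>k2^{k/3}$ has measure at most
\[
\sum_{m=0}^k2^{k-m}\frac{C2^m}{k^32^k}=\frac{C(k+1)}{k^3}.
\]
This is summable, so almost every $j$ lies in only finitely many of these
sets. If $2^{k-1}<L\le2^k$, then $[0,L]$ is a union of at most $k+1$
consecutive dyadic blocks. Let $t_L$ be the sum of their times $\tau(j)$.
Stationarity, the triangle inequality and \eqref{Ve} give
$V_{0,L}(j,t_L)^{1/2}\le C(k+1)k2^{k/3}$ for all large $k$. Finally let
$j_*\nearrow c/4$ along a sequence. \qed

\section{Proof of Theorem \ref{T3}}

Fix $j_*<c/4$ and consider currents in $(0,j_*]$. By \eqref{e2} with
$\e=j_1-j_*$ and Lemma \ref{tau-lm},
\begin{equation}\label{crude}
e_{x,y}(j)^{-2}\le C(y-x).
\end{equation}
Take the mean in Proposition \ref{main-prop}. In any process fed at
$a\le x$, and hence in any equilibrium of current $j$,
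\begin{equation}\label{mean}
\Bigl|\,\sum_{z=x+1}^yE\eta_z-\Theta_{x,y}(j)\Bigr|\le C/e_{x,y}(j).
\end{equation}
The sum on the left is additive over intervals. So for $x_0<\dots<x_n$,
\begin{equation}\label{add}
\Bigl|\Theta_{x_0,x_n}-\sum_{i=1}^n\Theta_{x_{i-1},x_i}\Bigr|
\le\frac C{e_{x_0,x_n}}+\sum_{i=1}^n\frac C{e_{x_{i-1},x_i}} .
\end{equation}

Put $\bar\Theta_L=\mathbb{E}\,\Theta_{0,L}$. Cut $[0,LL']$ into blocks of
length $L$, and also into blocks of length $L'$. Then \eqref{crude} and
\eqref{add} show that $\bar\Theta_L(j)/L$ is a Cauchy sequence. Call its
limit $\rho(j)$. This function is convex, and $\rho'\ge1$ by Lemma
\ref{tau-lm}. Taking $n$ blocks of length $L$ in \eqref{add} and letting
$n\to\infty$ gives
\begin{equation}\label{gap}
|\bar\Theta_L(j)-L\rho(j)|\le C\,\mathbb{E}\bigl[1/e_{0,L}(j)\bigr].
\end{equation}

By \eqref{crude}, \eqref{add} and the ergodic theorem applied to blocks,
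$\Theta_{0,L}(j)/L$ and $\Theta_{-L,0}(j)/L$ converge almost surely to
$\rho(j)$. By convexity this holds for all $j$ at once, and
$\tau_{0,L}(j)/L\to\rho'(j)$ wherever $\rho$ is differentiable. In an
equilibrium, the number of particles in an interval of length $L$ has
variance $O(L)$, by Theorem \ref{T1}, \eqref{Ve} and \eqref{crude}. Together
with \eqref{mean} and the Borel--Cantelli lemma along the squares, this
shows that the density is $\rho(j)$. A convex function is twice
differentiable almost everywhere, so \eqref{ass} holds for almost every
$j$.

Now assume \eqref{ass} at some $j<j_*$. Let $L$ be large and
$\e=L^{-1/3}$. Put $i_k=j+2k\e$ and $k_0=\lfloor\delta/\e\rfloor$, where
$\delta>0$ is so small that $i_k$ stays in a fixed compact subset of
$(0,j_*)$ for $|k|\le k_0+1$. Define
\[
b_k=\mathbb{E}\bigl[e_{0,L}(i_k)^{-2}\bigr].
\]
By convexity
\[
\e\osc(i_k,\e)\le\Theta(i_{k+1})-2\Theta(i_k)+\Theta(i_{k-1}).
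\]
By \eqref{ass}, the corresponding second difference of $\rho$ is at most
$C(1+k^2)\e^2$. Hence \eqref{e2} and \eqref{gap} give
\[
b_k\le\e^{-2}+C(1+k^2)L\e
+C\e^{-1}\bigl(b_{k-1}^{1/2}+b_k^{1/2}+b_{k+1}^{1/2}\bigr).
\]
Since $C\e^{-1}b^{1/2}\le b/5+C'\e^{-2}$, it follows that
\[
b_k\le\tfrac14(b_{k-1}+b_{k+1})+C(1+k^2)L^{2/3}
\qquad\text{for $|k|\le k_0$.}
\]
Iterate this $k_0$ times, and bound the remaining terms by \eqref{crude}:
\[
b_0\le CL^{2/3}\sum_{m\ge0}2^{-m}(1+m^2)+2^{-k_0}CL\le CL^{2/3}.
\]
By \eqref{Ve} this proves the theorem for large $L$. Bounded $L$ are
covered by \eqref{crude}. \qed

\section{Proof of Theorem \ref{T4}}

Throughout this section $x=0$, $y=L$, and the process is fed at $0$.

\subsection{Proof of part (a)}

For $t\ge0$ put
\[
Q=h_L(t)-N(0)=\min_{s\le t}\{N(s)-N(0)+d(s,t)\}.
\]
Let $Z$ be the infimum of the minimizers, and $\zeta_j=t-Z$. The law of
$\zeta_j$ does not depend on $t$.

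We first show that a small variance localizes $\zeta_j$. An extra arrival at
a time $v>0$ never lowers $Q$, and raises it by one if $Z>v$. An extra
arrival at a time $v<0$ never raises $Q$, and lowers it by one if $Z<v$. By
the Mecke formula, for $\xi>0$,
\begin{align*}
\Cov\bigl(Q,N(\xi)-N(0)\bigr)&\ge j\xi\,P(Z>\xi),\\
\Cov\bigl(Q,N(0)-N(-\xi)\bigr)&\le-j\xi\,P(Z<-\xi).
\end{align*}
The Cauchy--Schwarz inequality gives
\[
P(|\zeta_j-t|>\xi)\le2\bigl(V_L^*(j,t)/j\xi\bigr)^{1/2}.
\]

We may assume $\delta\le1/3$. Set
\[
\xi=400\,\delta L^{2/3}/j_0,\qquad K=1/\delta,\qquad
\e=\bigl(j_0/12K\xi\bigr)^{1/2}.
\]
Call $(j,t)\in[j_0,j_*]\times[0,AL]$ \emph{quiet} if
$V^*_L(j,t)\le\delta L^{2/3}$. For such a pair
\begin{equation}\label{quiet}
P(|\zeta_j-t|\le\xi)\ge9/10.
\end{equation}
Any two quiet pairs $(j,t)$ and $(j',t')$ satisfy the following.

\smallskip
(i) \emph{If $j\le j'$, then $t'\ge t-2\xi$.} Obtain the stream of rate $j'$
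by adding arrivals to the stream of rate $j$. This adds a nondecreasing
function of $s$ to the expression being minimized, so
$\zeta_{j'}\ge\zeta_j$. Now use \eqref{quiet}.

\smallskip
(ii) \emph{If $|j-j'|\le\e$, then $|t-t'|\notin(2\xi,K\xi]$.} Place the
endpoint at time $0$, so that $\zeta$ is the supremum of the $s\ge0$ that
minimize $N(-s)+d(-s,0)$. Let $\hat\zeta$ be defined in the same way with
$s$ restricted to $|s-t|\le(K+2)\xi$. Then $\hat\zeta=\zeta$ whenever
$|\zeta-t|\le(K+1)\xi$. The variable $\hat\zeta$ depends only on the clocks
and on the arrivals in an interval of length at most $6K\xi$. On this
interval the relative entropy of the two streams is at most
$6K\xi\e^2/j_0=1/2$. By Pinsker's inequality the two laws of $\hat\zeta$ are
within $1/2$ in total variation. If $2\xi<|t-t'|\le K\xi$, however,
\eqref{quiet} shows that they give probability $9/10$ to disjoint sets.

\smallskip
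Divide $[j_0,j_*]$ into $n\le1+1/\e$ intervals of length at most $\e$. Let
$\mathcal B_i$ be the set of times that form a quiet pair with some current
in the $i$th interval, and let $\ell_i$ be its diameter. By (i),
$\sum_i\ell_i\le AL+2n\xi$. By (ii), the part of $\mathcal B_i$ in any
interval of length $K\xi$ has diameter at most $2\xi$. So
$\bigcup_i\mathcal B_i$ is contained in a set of measure at most
\[
\sum_{i=1}^n2\xi\Bigl(\frac{\ell_i}{K\xi}+1\Bigr)
\le\frac{2AL}K+6n\xi\le2A\delta L+6\xi+CK^{1/2}\xi^{3/2}\le C\delta L .
\]
This proves part (a).

\subsection{Proof of part (b)}

We need an upper bound on $\Theta(j)$ for small $j$. Read a path backward
in time from $(L,0)$ to bond $0$, and record a word in three letters: free
jump, paid jump, paid ring. A word of cost $k$ has length at most $L+2k$.
It is determined by the positions and types of its $k$ paid letters. So
there are at most $2^k\binom{L+2k}{k}$ such words.

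Fix a word. Consider the schedule that, before each letter and at the end,
waits for the next ring of the current bond. By induction on the letters,
no path with this word lasts longer than this schedule. By the strong
Markov property its duration is a sum of independent exponential variables.
Among them are one of rate $p_z$ for each $z\in[0,L]$, and at most $2k$
others, of rate at least $c$.

Let $0<\theta\le c/2$. An exponential variable $W$ of rate at least $c$
satisfies $Ee^{\theta W}\le2$ and $Ee^{\theta(W-EW)}\le e^{\theta^2/c^2}$.
Summing over words,
\[
E\exp\bigl\{\theta(Y_j/j-M)\bigr\}
\le e^{\theta^2(L+1)/c^2}\sum_{k\ge0}\binom{L+2k}{k}
\bigl(8e^{-\theta/j}\bigr)^k .
\]
Take $\theta=\sqrt j$ and $w=64e^{-\theta/j}$, with $j$ so small that
$\theta\le c/2$ and $w\le1$. Since
\[
\binom{L+2k}{k}\le w^{-k}(1+w)^{L+2k}\le e^{wL}(4/w)^k,
\]
the sum over $k$ is at most $2e^{wL}$. Jensen's inequality gives
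\[
\Theta(j)/j\le M+C\sqrt j\,L+1/\sqrt j .
\]
By convexity and the bound $\Theta(j_0)\ge j_0M$ of Lemma \ref{tau-lm},
\[
\tau(j_0)\le\frac{\Theta(2j_0)-\Theta(j_0)}{j_0}
\le M+C\sqrt{j_0}\,L+2/\sqrt{j_0}
\]
for small $j_0$. The same lemma gives $\tau(j_*)\ge M+Le^{-1/j_*}$. Choose
$j_0$ small and then $L_0$ large. For $L\ge L_0$ we get
\[
\tau(j_*)-\tau(j_0)\ge\tfrac12e^{-1/j_*}L .
\]

Since $\tau$ is continuous, $\tau([j_0,j_*])$ is an interval of at least
this length. It lies in $[0,AL]$ with $A=A(c,j_*)$. Choose $\delta$ so small
that the exceptional set of part (a) cannot cover this interval. Then
$V_L^*(j,\tau(j))\ge\delta L^{2/3}$ for some $j\in[j_0,j_*]$. \qed

\end{document}
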